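\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\pv}{p.v.}

\title[Van Hove asymptotics for percolation Hamiltonians]{Van Hove asymptotics for percolation Hamiltonians: higher terms and a logarithmic correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the graph Laplacian of supercritical bond percolation on $\ZZ^d$, $d\ge2$. Its integrated density of states is known to grow like $E^{d/2}$ at the lower spectral edge. For every $p\in(p_c,1)$ we prove an asymptotic expansion with error $O(E^{d+1/200})$. In odd dimensions the expansion has the same form as for a periodic graph. In even dimensions it contains an additional term $bE^d\ln(1/E)$, and we give a formula for $b$ which shows that it is strictly positive.
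\end{abstract}

\maketitle

\section{Introduction}

This paper takes up a question studied in \cite{KM,MS,AV,SSV}. If vertices or edges of an infinite graph are removed at random, how much spectrum does the Laplacian of the remaining graph have near a spectral edge? The answer is expressed through the integrated density of states $N(E)$, the number of eigenvalues up to $E$ per vertex.

Two kinds of answer are familiar. When low energies require rare local configurations, $N$ is exponentially small. This is a \emph{Lifshitz tail}, as in the Anderson model \cite{Si}. When low energies are carried by long waves, $N$ obeys a power law, called \emph{van Hove asymptotics}. For the Laplacian of a connected $\ZZ^d$-periodic graph, for instance, $N(E)$ equals $E^{d/2}$ times a convergent power series in $E$.

Percolation Hamiltonians, which go back to \cite{dGLM}, show both kinds of behaviour; see \cite{Ve} for the foundations and \cite{MS11} for a survey. With Dirichlet conditions there is a Lifshitz tail with exponent $d/2$ for every $p\in(0,1)$. This was proved for $\ZZ^d$ in \cite{KM,MS}. For Cayley graphs of polynomial growth it is due to Antunovi\'c and Veseli\'c \cite{AV} below the threshold $p_c$, and to Samavat, Stollmann and Veseli\'c \cite{SSV} in general. That exponent does not register the percolation transition. The Neumann Laplacian does. On $\ZZ^d$ it has a Lifshitz tail for $p<p_c$ \cite{KM}, while for $p>p_c$ M\"uller and Stollmann \cite{MS} proved
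\[
\lim_{E\searrow0}\frac{\ln(N(E)-N(0))}{\ln E}=\frac d2 .
\]
Thus the infinite cluster imitates a crystal at low energy. One would like to know how accurate the imitation is and where it ends.

The local limit theorem of \cite{BH} and Karamata's theorem identify the constant in front of $E^{d/2}$. Dario and Gu \cite{DG} proved the local limit theorem with a nearly optimal rate, but a power rate for a Laplace transform yields in general only a logarithmic rate for the distribution function. For uniformly elliptic media, higher order homogenization gives dispersive estimates near the edge \cite{DuG}, and at small contrast the averaged Green function at energy zero is known to high order \cite{Bo,KL}. These results do not give a second term for $N$.

We prove (theorem \ref{main}) that for all $d\ge2$ and $p\in(p_c,1)$
\[
N(E)-N(0)=\sum_{0\le j\le d/2}c_jE^{d/2+j}+bE^d\ln\frac1E+O(E^{d+1/200}),
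\]
where $b=0$ if $d$ is odd and $b>0$ if $d$ is even. In the plane, the second term is therefore already one that no periodic graph has. Non-analytic corrections of this kind are predicted by perturbation theory in the physics literature \cite{DE}. The order $E^d$ is a natural barrier. A wave of energy $E$ is expected to be scattered at the Rayleigh rate $E^{1+d/2}$, and an interval of that length holds about $E^d$ states per vertex. To go below this error one has to count eigenvalues in intervals too short for plane waves to serve as approximate eigenfunctions.

The proof uses the Birman--Schwinger principle to remove all length scales below the wavelength. What remains is a convolution operator with a weak random perturbation, even when $p$ is close to $p_c$. Section \ref{s:count} counts the eigenvalues of such operators. It uses the bootstrap of local laws for random matrices \cite{EKYY}. It also borrows from Black, Drogin and Hern\'andez \cite{BDH} the idea of passing the scattering scale by means of $L^p\to L^q$ bounds. Section \ref{s:appl} carries out the reduction and obtains the expansion by comparing different wavelengths. There we rely on the homogenization estimates of \cite{AD,Da,DG}, and we describe the effect of one edge through correctors, as in \cite{DGO}.

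We treat bond percolation on $\ZZ^d$ because those estimates are available there. The exponent $1/200$ is not optimal. We do not obtain an expansion to all orders, and we prove nothing about the spectral type. Much finer results have recently been announced for weak independent potentials \cite{OA,YY}. They do not cover the present model and are not used.

\section{Preliminaries}

Fix $d\ge2$ and $p\in(p_c,1)$. Let $\omega_e$, for $e$ an edge of $\ZZ^d$, be independent, equal to $1$ (open) with probability $p$ and to $0$ otherwise. The \emph{Neumann Laplacian} and its integrated density of states are
\[
\Delta_\omega u(x)=\sum_{y\sim x}\omega_{\{x,y\}}(u(x)-u(y)),\qquad
N(E)=\bE\,\big[1_{[0,E]}(\Delta_\omega)(0,0)\big].
\]
Let $g_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, and let $B_r(y)$ be the Euclidean ball. We use the following known results. The random variables $\mathcal T_y,\mathcal X_y,\mathcal Z_{x,y}$ in them have stretched exponential tails, uniformly in $x,y$.

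\begin{proposition}\label{known}
\begin{enumerate}
\item \cite[Chapter 8]{Gr} Almost surely there is exactly one infinite cluster $\cC$. Put $\theta=\bP(0\in\cC)$. The probability that the cluster of $0$ is finite and has diameter at least $n$ is at most $Ce^{-cn}$.
\item \cite[Theorem 1]{DG} There is $D>0$ such that for $x,y\in\cC$ and $t\ge\max(\mathcal T_y,|x-y|)$,
\[
|e^{-t\Delta_\omega}(x,y)-\theta^{-1}g_{Dt}(x-y)|\le Ct^{-d/2-1/3}e^{-|x-y|^2/Ct}.
\]
\item \cite[Theorem 2]{AD} If $R\ge2r\ge2\mathcal X_y$ and $\Delta_\omega w=0$ on $\cC\cap B_R(y)$, then
\[
\inf_{a\in\RR}r^{-d}\sum_{\cC\cap B_r(y)}|w-a|^2\le C(r/R)^2R^{-d}\sum_{\cC\cap B_R(y)}|w|^2 .
\]
\item \cite[Theorem 1]{Da} There is $h:\cC\to\RR^d$ with $\Delta_\omega h=0$ and translation covariant increments such that, for $x,y\in\cC$,
\[
|h(x)-h(y)-(x-y)|\le\mathcal Z_{x,y}\ln^{1/2}(2+|x-y|).
\]
\end{enumerate}
\end{proposition}

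Given an edge $e$, let $\omega^+$ and $\omega^-$ be $\omega$ with $e$ opened and closed, and put $\partial_eX=X(\omega^+)-X(\omega^-)$. By (1), the set $F_e=\cC(\omega^+)\setminus\cC(\omega^-)$ is finite and its diameter has an exponential tail. Let $y_e$ and $y_e'$ be the lower and upper endpoints of $e$. Order the edges lexicographically by $y_e$ and then by direction, and let $\bE_{<e}$ be conditional expectation given the edges before $e$. For bounded $X,Y$ and $n\ge2$,
\begin{gather}
\|X-\bE X\|_{L^n(\bP)}\le C_n\Big\|\Big(\sum_e|\partial_eX|^2\Big)^{1/2}\Big\|_{L^n(\bP)},\label{ES}\\
\bE[(X-\bE X)(Y-\bE Y)]=p(1-p)\sum_e\bE\big[\bE_{<e}\partial_eX\cdot\bE_{<e}\partial_eY\big].\label{cov}
\end{gather}
The first formula is the moment inequality of \cite{BBLM}. It may also be applied to a subset of the edges, conditionally on the others. The second is checked on the orthogonal basis of finite products $\prod(\omega_e-p)$.

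Our estimates involve a large real parameter $\ell$. For deterministic $a>0$ we write $X\prec a$, or $X=O_\prec(a)$, if
\[
\|X\|_{L^n(\bP)}\le C_{n,\epsilon}\,\ell^\epsilon a\qquad\text{for all }n<\infty,\ \epsilon>0,
\]
uniformly in the remaining variables. This relation is compatible with sums, products, conditional expectations, maxima of $\ell^C$ terms, and the passage from $\omega$ to $\omega^\pm$. We call $X$ \emph{negligible} if $X\prec\ell^{-m}$ for all $m$.

\begin{lemma}\label{lip}
For each edge $\{y,y'\}$ there is a random variable $Y\prec1$ such that, if $y,y'\in\cC$, then for all $2\le R\le\ell$ and $w:\cC\to\RR$,
\[
|w(y')-w(y)|\le Y\Big(R^{-1}\max_{\cC\cap B_{R+1}(y)}|w|+R\max_{\cC\cap B_R(y)}|\Delta_\omega w|\Big).
\]
\end{lemma}

\begin{proof}
For harmonic $w$ use proposition \ref{known}(3) with $r=\max(\mathcal X_y,2)$; the case $R<2r$ is trivial. Now let $2\le r\le R$. By (2), the random walk started in $\cC\cap B_r(y)$ is outside this ball at time $Cr^2+\max_{B_\ell(y)}\mathcal T$ with probability at least $1/2$. Its mean exit time is therefore at most $Y'r^2$, with $Y'\prec1$. Let $w_r$ be harmonic in $B_r(y)$ and equal to $w$ outside. Then $|w-w_r|\le Y'r^2\max|\Delta_\omega w|$. Write
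\[
w=w_R+(w_{R/2}-w_R)+\dots+(w_{r_0}-w_{2r_0})+(w-w_{r_0}),\qquad 2\le r_0<4,
\]
and apply the harmonic case to every term but the last.
\end{proof}

From now on we identify $\ZZ^d$ with $\LL=\ell^{-1}\ZZ^d$ and measure lengths in $\LL$. Put
\[
\lambda=\ell^{-d/2},\qquad\jb x=1+|x|.
\]
Integrals, $L^n$ norms and operator kernels on $\LL$ refer to $\ell^{-d}$ times counting measure. Convolution operators are identified with their symbols on $\BB=[-\pi\ell,\pi\ell]^d$, and $d\xi$ denotes Lebesgue measure divided by $(2\pi)^d$. A bound containing $\jb x^{-\infty}$ is meant to hold with $\jb x^{-m}$ for every $m$. A function on $\BB$ or $\BB^2$ is $O^*(a)$ if it and all its derivatives are $\prec a\jb\xi^{-\infty}$, where $\xi$ is the full variable. A smooth periodic symbol which is $O^*(a)$ has a kernel $\prec a\jb x^{-\infty}$.

\begin{remark}\label{interp}
Let $\ell^{-C}\le a\le1$. We use two interpolation rules. First, $X\prec a$ and $X\prec\ell^C\jb x^{-\infty}$ together imply $X\prec a\jb x^{-\infty}$, by taking geometric means. Second, let a deterministic function on a fixed convex body be $\prec a$, with each derivative bounded uniformly in $\ell$. Then each derivative is $\prec a$, by the Landau--Kolmogorov inequalities.
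\end{remark}

The bounded translation covariant random operators on $L^2(\LL)$ form a finite von Neumann algebra with trace $\tau(X)=\bE X(0,0)$. Here $\tau(1)=\ell^d$, and $\tau(m)=\int_\BB m\,d\xi$ for a symbol $m$. H\"older's inequality and the min-max principle hold for $\tau$ \cite{FK}. Hence eigenvalue counting functions obey the rules known for matrices. A perturbation changes them by at most its rank, that is, the trace of its range projection. Sylvester's law of inertia holds, and $X^*X$ and $XX^*$ have the same spectral distribution on $(0,\infty)$.

\section{Eigenvalue counting for weakly random convolution operators}\label{s:count}

This section contains the spectral part of the argument and does not use the geometry of percolation. Put $\kappa=1/8$ and, for $|s|\le1/4$,
\[
\nu(\xi)=|\xi|^2+e^{-\kappa|\xi|^2}-s\ge\tfrac34,\qquad
\bar f(\xi)=\frac{e^{-\kappa|\xi|^2}}{\nu(\xi)}=1+\frac{s-|\xi|^2}{\nu(\xi)} .
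\]
Let $T=T_\ell$ be a family of covariant real symmetric operators on $L^2(\LL)$. Put $f=\bE T$ and $W=T-f$. With $e_i$ the edge in direction $i$ with lower endpoint $0$, define
\[
S(\xi,\xi')=p(1-p)\ell^d\sum_{i=1}^d\bE\Big|\iint e^{-i\xi\cdot x}\,\bE_{<e_i}\partial_{e_i}T(x,x')\,e^{i\xi'\cdot x'}dx\,dx'\Big|^2 .
\]
This function is nonnegative and symmetric. By \eqref{cov}, for every symbol $m$,
\begin{equation}\label{WmW}
\bE[WmW](\xi)=\int_\BB S(\xi,\xi')m(\xi')\,d\xi' .
\end{equation}
We assume:
\begin{enumerate}
\item[(T1)] $T\ge0$ and $|T(x,x')|\le Ce^{-c|x-x'|}$ almost surely;
\item[(T2)] $\partial_eT(x,x')\prec\lambda^2\jb{x-y_e}^{-\infty}\jb{x'-y_e}^{-\infty}$;
\item[(T3)] $f=\bar f+O^*(\ell^{-1/4})$ and $\lambda^{-2}S=\bar S+O^*(\ell^{-1/4})$, where $\bar S$ is a Schwartz function independent of $\ell$.
\end{enumerate}
By \eqref{ES} and (T2), $W(x,x')\prec\lambda\jb{x-x'}^{-\infty}$. Thus $\lambda$ plays the role of a coupling constant.

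\begin{theorem}\label{count}
Fix $s\in(0,1/4]$ and assume {\rm(T1)--(T3)}. Then
\[
\tau\big(1_{[1,\infty)}(T)\big)=\int_{\{f\ge1\}}d\xi+\lambda^2\beta+O_\prec(\lambda^2\ell^{-1/96}),
\]
where
\[
\beta=\iint\bar S(\xi,\xi')\,\delta(\bar f(\xi)-1)\,\pv\frac1{1-\bar f(\xi')}\,d\xi\,d\xi' .
\]
\end{theorem}

The proof requires the resolvent at a distance less than $\lambda^2$ from the real axis. We begin with a deterministic estimate. Throughout, $z=1+i\eta$.

\begin{lemma}\label{sing}
Let $\tilde f=\bar f+O^*(\ell^{-1/4})$ with $\Im\tilde f\le0$. For $0<\eta\le1$ and $n\ge1$,
\[
\Big|\int_\BB\frac{\phi\,d\xi}{(\tilde f-z)^n}\Big|\le C_n\big(\|\phi\|_{L^1}+\|\phi\|_{C^n(B_1(0))}\big).
\]
\end{lemma}

\begin{proof}
Outside a fixed thin shell around $|\xi|^2=s$, the denominator is bounded below. In the shell, the radial derivative of $\Re\tilde f$ is bounded away from zero. After a smooth cutoff, $n$ radial integrations by parts replace $(\tilde f-z)^{-n}$ by $\ln(\tilde f-z)$. This function has bounded $L^1$ norm on the shell, because $\tilde f-z$ stays in the lower half-plane.
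\end{proof}

For $\lambda^3\le\eta\le1$ put
\begin{gather*}
G=(T-z)^{-1},\qquad G_0=(f-z)^{-1},\qquad\bar G=\bE G,\\
\Sigma=\bE[W\bar GW],\qquad M=(f-\Sigma-z)^{-1}.
\end{gather*}
By \eqref{WmW}, $\Im\Sigma\ge0$, so $M$ is well defined. We remove the singular part of the kernels by setting $\Gamma=G+1/z=TG/z$ and $\Gamma_M=M+1/z$. A statement such as $\Gamma\prec\Lambda$ refers to all values of the kernel.

We record three elementary facts. Let $\delta_x$ be the vector representing evaluation at $x$. Since $\Im(TG)=\eta T|G|^2$, the bound $\Gamma\prec\Lambda$ implies
\begin{equation}\label{ward}
\|\Gamma(x,\cdot)\|_2\le C\|T^{1/2}G\delta_x\|_2\prec(\Lambda/\eta)^{1/2}.
\end{equation}
For $\eta'\le\eta$ we have $|G(1+i\eta')|\le(\eta/\eta')|G(z)|$. The resolvent identity and \eqref{ward} then give
\begin{equation}\label{mono}
\Gamma(z)\prec\Lambda\quad\Longrightarrow\quad\Gamma(1+i\eta')\prec\Lambda\eta/\eta' .
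\end{equation}
Finally, (T1) and the Combes--Thomas estimate give $|\Gamma(x,x')|\le\ell^Ce^{-c\eta|x-x'|}$. Integrals involving $\Gamma(x,\cdot)$ can therefore be restricted to a ball of radius $\ell^C$, on which pointwise bounds $\prec$ hold simultaneously.

\begin{lemma}\label{Mbounds}
Suppose $\Gamma\prec\Lambda$, where $1\le\Lambda\le\lambda^{-1}$. Then $\Sigma=O^*(\lambda^2\Lambda)$ and
\begin{gather}
\Gamma_M\prec1,\qquad\|\Gamma_M(0,\cdot)\|_2\prec\eta^{-1/2},\qquad(M-G_0)(0,x)\prec\lambda^2\Lambda\jb x^2,\label{M1}\\
\tau(M-G_0)=\int_\BB\frac{\Sigma\,d\xi}{(f-z)^2}+O_\prec(\lambda^4\Lambda^2).\label{M2}
\end{gather}
If moreover $\lambda^2\Lambda\le\ell^{-c}\eta$ for a fixed $c>0$, then
\begin{equation}\label{M3}
\Gamma_M(0,x)\prec\jb x^{-(d-1)/2},\qquad\|\Gamma_M(0,\cdot)\|_4\prec1 .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\Sigma$ follows from \eqref{WmW} and Parseval's formula in $\xi'$. The symbol of $\Gamma_M$ is $(f-\Sigma)/(z(f-\Sigma-z))$. Its modulus is $\prec\jb\xi^{-\infty}/(|\Re(f-\Sigma)-1|+\eta)$, which gives the first two bounds in \eqref{M1}. For the third bound and for \eqref{M2}, apply Taylor's formula in $u\in[0,1]$ to $(f-u\Sigma-z)^{-1}$ and use lemma \ref{sing}.

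Away from the sphere $|\xi|^2=s$ the symbol of $\Gamma_M$ is $O^*(1)$. Near the sphere we integrate first over the level sets $\{f=r\}$, which are close to spheres in every $C^n$ norm. Under the last assumption, the restriction of the symbol to $\{f=r\}$ has $C^n$ norm at most $C_n/|r-z|$. Stationary phase and integration in $r$ give the first bound in \eqref{M3}. For the second, use the first on $|x|\le1/\eta$, and combine it with the $L^2$ bound on $|x|>1/\eta$.
\end{proof}

The next lemma is the probabilistic step.

\begin{lemma}\label{dyson}
Suppose $\Gamma\prec\Lambda$ and $\|\Gamma(x,\cdot)\|_4\prec\Phi$, where $1\le\Lambda\le\lambda^{-1}$ and $\Phi\ge1$. Then
\[
G-\bar G\prec\lambda\Phi^2,\qquad\bar G-M\prec\lambda^3\Lambda^3\Phi^2/\eta .
\]
\end{lemma}

\begin{proof}
Let $G^e$ be the resolvent after flipping $e$, and let $V=\pm\partial_eT$ be the change of $T$. Then $G^e-G=-G(V-VG^eV)G$, and the middle factor obeys the bound in (T2). Hence, for a large fixed $m$,
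\[
|\partial_eG(x,x')|\le\lambda^2Y_e\,\gamma_x(y_e)\gamma_{x'}(y_e),\qquad
\gamma_x=\jb{\cdot-x}^{-m}+|\Gamma(x,\cdot)|*\jb\cdot^{-m},
\]
with $Y_e\prec1$. Since $\|\gamma_x\|_4\prec\Phi$, we get $\sum_e|\partial_eG(x,x')|^2\prec\lambda^4\ell^d\Phi^4=\lambda^2\Phi^4$. Now \eqref{ES} gives the first claim.

For the second, write $\bar G-M=-M\mathcal R$ with the convolution operator $\mathcal R=\bE[(W+\Sigma)G]$. Fix $\epsilon>0$ and put $R=\ell^\epsilon$. Let $\omega'$ and $\omega''$ arise from $\omega$ by independently resampling the edges in $B_R(0)$ and in $B_{3R}(0)$. We mark the corresponding operators by primes. By (T2) and the conditional form of \eqref{ES}, the kernels $T-T'$ and $T-T''$ are $\prec\lambda$ and decay rapidly in both variables outside the resampled ball. For the same reason $T(x,\cdot)$ is, up to a negligible error, a function of the edges in $B_R(x)$.

Consider the row vectors $w=W(0,\cdot)$ and $\sigma=w\bar G(T-T')$. Up to negligible errors, $w$ is independent of $\omega'$ and $\sigma$ is independent of $\omega''$. As $\bE w=0$, we have with negligible errors
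\[
\bE[wG']=0,\qquad\bE\sigma=\Sigma(0,\cdot),\qquad\bE[\sigma G'']=(\Sigma\bar G)(0,\cdot).
\]
Insert $G=G'-G'(T-T')G$ and $G=G''-G(T-T'')G''$. With a negligible error,
\[
\mathcal R(0,\cdot)=-\bE\big[w(G'-\bar G)(T-T')\,G\big]+\bE\big[\sigma G(T-T'')\,G''\big].
\]
In both terms, the row vector in front of the last resolvent is $\prec R^C\lambda^3\Lambda^2\Phi^2$ and decays rapidly outside $B_{3R}(0)$. Since $\epsilon$ is arbitrary, \eqref{ward} yields
\[
\mathcal R\prec\lambda^3\Lambda^3\Phi^2,\qquad\|\mathcal R(0,\cdot)\|_2\prec\lambda^3\Lambda^3\Phi^2\eta^{-1/2}.
\]
The claim follows from $M=\Gamma_M-1/z$, \eqref{M1} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{local}
Let $a=1/(48d)$. For $\lambda^{2+a}\le\eta\le1$ we have $\Gamma\prec\lambda^{-2a}$ and $\bar G-M\prec\lambda^{2+2a}/\eta$.
\end{proposition}

\begin{proof}
Let $\eta_0=\lambda^{2-a}$. We first show that for $\eta\ge\eta_0$,
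\begin{equation}\label{stage1}
\Gamma(x,x')\prec\jb{x-x'}^{-1/2}+\lambda,\qquad\|\Gamma(x,\cdot)\|_4\prec1 .
\end{equation}
At $\eta=1$, (T1) gives $\Gamma\prec1$. By \eqref{mono} we may lower $\eta$ in finitely many steps of ratio $\lambda^{a/4}$. It therefore suffices to prove \eqref{stage1} assuming $\Gamma\prec\Lambda=\lambda^{-a/4}$. In that case \eqref{M3} applies. If $G-M\prec\delta$, then \eqref{ward}, \eqref{M1} and \eqref{M3} allow the choice $\Phi^2=1+\delta(\Lambda/\eta)^{1/2}$. Since $\lambda^2\Lambda^3\le\eta$, lemma \ref{dyson} gives
\[
G-M\prec\lambda\Phi^2\le\lambda+\lambda^{a/4}\delta .
\]
Starting from $\delta=\Lambda$, finitely many repetitions give $G-M\prec\lambda$, and \eqref{stage1} follows. Lemma \ref{dyson} with $\Lambda=\Phi=1$ now proves the proposition for $\eta\ge\eta_0$.

Next let $\lambda^{2+a}\le\eta\le\eta_0$ and $z_0=1+i\eta_0$. By \eqref{mono}, $\Gamma\prec\Lambda=\lambda^{-2a}$. With $X=T^{1/2}G(z_0)$,
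\begin{equation}\label{split}
TG(z)\delta_x=TG(z_0)\delta_x+(z-z_0)X\,T^{1/2}G(z)\delta_x .
\end{equation}
We estimate the $L^4$ norm on the ball of radius $\lambda^{-4}$ around $x$; the rest is negligible. On this ball, split the kernel of $\eta_0XX^*=\Im(TG(z_0))$ at distance $\lambda^{-1/d}$ from the diagonal. By \eqref{stage1}, the near part has norm $\prec1$ from $L^1$ to $L^\infty$ and norm $\prec\lambda^{-1}$ on $L^2$. For the far part these norms are $\prec\lambda^{1/(2d)}$ and $\prec\lambda^{-2}$. By the Riesz--Thorin theorem, both parts have norm $\prec\lambda^{12a-1}$ from $L^{4/3}$ to $L^4$. So the square of the norm of $X$ from $L^2$ to $L^4$ of the ball is $\prec\lambda^{12a-1}/\eta_0$. Now \eqref{split}, \eqref{stage1} and \eqref{ward} give
\[
\|\Gamma(x,\cdot)\|_4^2\prec1+\eta_0\lambda^{12a-1}\Lambda/\eta\prec\lambda^{8a-1}.
\]
Lemma \ref{dyson} with $\Phi^2=\lambda^{8a-1}$ completes the proof.
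\end{proof}

\begin{proof}[Proof of theorem \ref{count}]
Put $\eta_1=\lambda^{2+a}=\lambda^2\ell^{-1/96}$ and
\[
I(z)=\iint\frac{S(\xi,\xi')\,d\xi\,d\xi'}{(f(\xi)-z)(f(\xi')-z)} .
\]
For $\eta_1\le\eta\le1$, proposition \ref{local} and \eqref{M1} give $(\bar G-G_0)(0,x)\prec\lambda^a\jb x^2$. Hence $\Sigma=\bE[WG_0W]+O^*(\lambda^{2+a})$. By \eqref{M2}, lemma \ref{sing} and the symmetry of $S$,
\[
\tau(G-G_0)=\tfrac12I'(z)+O_\prec(\lambda^{2+a}/\eta).
\]
For $\eta\ge1$, expand $G$ to second order in $W$. This gives the same main term, with error at most $\eta^{-4}\tau(|W|^3)\le\eta^{-4}(\tau(W^2)\tau(W^4))^{1/2}\prec\lambda^3\eta^{-4}$.

For real $x$,
\[
1_{[0,\infty)}(x)=\frac12+\frac1\pi\int_{\eta_1}^\infty\frac{x\,d\eta}{x^2+\eta^2}+\frac{\eta_1x}{\pi(x^2+\eta_1^2)}+O\Big(\frac{\eta_1^2}{x^2+\eta_1^2}\Big).
\]
Apply this to $T-1$ and to $f-1$, take traces and subtract. At $\eta=\eta_1$ we have $\tau(G-G_0)\prec1$. Also $\Im\tau(G_0)\prec1$ there, by lemma \ref{sing} and $\ell^d\eta_1\le1$. So the last two terms contribute $O_\prec(\eta_1)$, and
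\[
\tau\big(1_{[1,\infty)}(T)\big)-\int_{\{f\ge1\}}d\xi=-\frac1{2\pi}\Im I(1+i\eta_1)+O_\prec(\eta_1).
\]
In $I$ we now replace $S$ by $\lambda^2\bar S$, $f$ by $\bar f$, and $\eta_1$ by $0+$. Interpolating linearly and using lemma \ref{sing} in each variable, we see that this costs $O_\prec(\lambda^2\ell^{-1/4})$. The formula $(x-i0)^{-1}=\pv x^{-1}+i\pi\delta(x)$ turns the result into $\lambda^2\beta$.
\end{proof}

\section{Application to supercritical percolation}\label{s:appl}

We return to $\Delta_\omega$. Opening an edge $e$ can affect the infinite cluster in two ways. It can add $|F_e|$ vertices, or it can create a new connection between two vertices of $\cC(\omega^-)$. In the second case let $\zeta_e^\pm=h(y_e')-h(y_e)$, computed in $\omega^\pm$, and put $X_e=D^{-1}\zeta_e^-\otimes\zeta_e^+$. Otherwise put $X_e=0$. Define
\[
m_i=\bE_{<e_i}|F_{e_i}|,\qquad X_i=\bE_{<e_i}X_{e_i}.
\]
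These random variables do not depend on $\ell$ and have finite moments of all orders.

\begin{theorem}\label{main}
Let $d\ge2$ and $p\in(p_c,1)$. There are real constants $c_j$ and $b$ such that, as $E\searrow0$,
\[
N(E)-N(0)=\sum_{0\le j\le d/2}c_jE^{d/2+j}+bE^d\ln\frac1E+O(E^{d+1/200}).
\]
The constant $c_0$ is the volume of the unit ball divided by $(2\pi)^dD^{d/2}$. If $d$ is odd, then $b=0$. If $d$ is even, then
\[
b=\frac{c_0^2\,p(1-p)}{4\theta^2}\sum_{i=1}^d\bE\big[d^2m_i^2+\|X_i\|_{\rm HS}^2\big]>0 .
\]
\end{theorem}

The proof has three parts. We express $N(E)$, for $E$ of order $\ell^{-2}$, through an operator $T$. We verify (T1)--(T3) for it. Finally we compare different values of $\ell$ to find how the set $\{f\ge1\}$ depends on $\ell$.

Let $A=\ell^2D^{-1}\Delta_\omega$ on $L^2(\cC)\subset L^2(\LL)$. Let $A_0$ be $\ell^2$ times the Laplacian of the full lattice. Its symbol is $|\xi|^2+O(\ell^{-2}|\xi|^4)$ and is at least $c|\xi|^2$ on $\BB$. Define
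\[
K=\theta^{-1/2}e^{-\kappa A_0/2}:L^2(\cC)\to L^2(\LL),\qquad P=e^{-\kappa A},\qquad\Xi=P-K^*K .
\]
The operator $\Xi$ is small except in rare regions. To cut these off, put
\[
U(x)=\int_\cC|\Xi(x,y)|\,dy,\qquad\chi=\min(1,\ell^{-1/2}/U),\qquad\Pi=P-\chi\Xi\chi .
\]
Then $\Pi=K^*K+Z$ with $Z=(1-\chi)\Xi+\chi\Xi(1-\chi)$. For $|s|\le1/4$ set
\[
R_s=(A+\Pi-s)^{-1},\qquad T=KR_sK^*,
\]
and extend kernels on $\cC$ by zero.

\begin{lemma}\label{reduce}
The following hold for large $\ell$, uniformly in $|s|\le1/4$.
\begin{enumerate}
\item We have $A+\Pi-s\ge1/2$, and $R_s$ has norm at most $4$ on $L^\infty(\cC)$. There is $\alpha>0$ such that $\|e^{\alpha\phi}R_se^{-\alpha\phi}\|\le4$ on $L^2(\cC)$ for all bounded $1$-Lipschitz $\phi$.
\item $\partial_eR_s(x,x')\prec\ell^C\jb{x-y_e}^{-\infty}\jb{x'-y_e}^{-\infty}$.
\item $Z(x,x')\prec\ell^{-m}\jb{x-x'}^{-\infty}$ for every $m$.
\item For $s>0$, the difference between $\ell^d(N(Ds\ell^{-2})-N(0))$ and $\tau(1_{[1,\infty)}(T))$ is negligible.
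\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Schur's test, $\Pi-P$ has norm at most $\ell^{-1/2}$ on $L^2$ and on $L^\infty$. Since $A+P\ge1$, the first claim follows. Put $J=(1+A)^{-1}$. Then $J(1-P)$ is an integral of the contractions $e^{-tA}$ against a signed measure of total variation $2(1-e^{-\kappa})\le1/4$. So $J(1+s-\Pi)$ has norm at most $3/4$ on $L^\infty$, and
\begin{equation}\label{neumann}
R_s=\big(1-J(1+s-\Pi)\big)^{-1}J
\end{equation}
gives the second claim. For real $|\alpha|\le1$, the real part of $e^{\alpha\phi}Ae^{-\alpha\phi}$ is at least $A-C\alpha^2$, and likewise for $A_0$. Hence $e^{\alpha\phi}\Pi e^{-\alpha\phi}$ is bounded uniformly for complex $|\alpha|\le1$. By Cauchy's estimate it differs from $\Pi$ by $O(|\alpha|)$. For small $\alpha$, the conjugate of $A+\Pi-s$ therefore has real part at least $1/4$, which is the third claim.

(2) By the preceding argument, the kernels of $R_s$, of $K^*K$ and of $e^{-tA}$, $t\le1$, are at most $\ell^Ce^{-c|x-x'|}$. Let $\rho(x)$ be the distance from $x$ to $F_e\cup e$. Then
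\[
|\partial_e(A+\Pi)(x,x')|\le\ell^Ce^{-c\rho(x)-c\rho(x')}.
\]
This is immediate for $A$ and $K^*K$ and follows from Duhamel's formula for $P$. It passes to $\chi\Xi\chi$ because $\chi$ is an $\ell^{1/2}$-Lipschitz function of $U$. The resolvent identity gives the same bound for $\partial_eR_s$, and the tail bound for $F_e$ finishes the argument.

(3) Proposition \ref{known}(2) gives, for $t\ge1/\ell$ and on the event $x\in\cC$,
\begin{equation}\label{heat}
\int_\cC|e^{-tA}(x,y)-\theta^{-1}g_t(x-y)|\,dy\prec(\ell^2t)^{-1/3}.
\end{equation}
The distant points excluded in that proposition are covered by Davies' bound, which in the original units reads $e^{-t\Delta_\omega}(x,y)\le e^{-\alpha|x-y|+C\alpha^2t}$ for $0\le\alpha\le1$. Together with the local limit theorem for $A_0$, \eqref{heat} yields $U\prec\ell^{-2/3}$. So $\bP(x\in\cC,\ \chi(x)<1)$ is negligible, and (3) follows.

(4) A connected graph with $n$ vertices has no eigenvalue in $(0,n^{-2})$. The finite clusters therefore contribute a negligible amount to $N(Ds\ell^{-2})-N(0)$. The infinite cluster contributes $\ell^{-d}\tau(1_{(-\infty,s]}(A))$, since $A$ has trivial kernel. The rank of $Z$ is negligible, so we may replace $A$ by $A+Z$. With $Y=KR_s^{1/2}$,
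\[
A+Z-s=R_s^{-1/2}(1-Y^*Y)R_s^{-1/2},\qquad YY^*=T .
\]
The claim follows from the law of inertia.
\end{proof}

Let $v$ be the Schwartz function on $\RR^d$ with $\hat v(\xi)=e^{-\kappa|\xi|^2/2}/\nu(\xi)$.

\begin{lemma}\label{verify}
The operator $T$ satisfies {\rm(T1)--(T3)}, uniformly in $|s|\le1/4$, with $\bar S=\hat v(\xi)^2\hat v(\xi')^2Q$ and
\[
Q=\frac{p(1-p)}{\theta^2}\sum_{i=1}^d\bE\Big[\big(m_i(|\xi|^2+|\xi'|^2-s)-\xi\cdot X_i\xi'\big)^2\Big].
\]
Every derivative of $f$ with respect to $(\xi,s)$ is bounded uniformly in $\ell$.
\end{lemma}

\begin{proof}
Put $k_x=\theta^{-1/2}e^{-\kappa A_0/2}(x,\cdot)$ and $u_x=R_sk_x$, so that $T(x,x')=\int_\cC u_xk_{x'}$. The function $k_x$ is bounded, and so is $\|e^{\alpha|\cdot-x|}k_x\|_2$. Lemma \ref{reduce}(1) gives (T1) and the same kernel bound for all $s$-derivatives of $T$, hence the last assertion. It also gives $|u_x|+|Au_x|\le C$.

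\emph{Step 1: the limit of $u_x$.} Let $\bar u_x=\theta^{-1/2}v(\cdot-x)$. By \eqref{ES} and the tail bound for $F_e$, every deterministic $\phi\in L^1(\LL)$ satisfies
\begin{equation}\label{dens}
\int_\cC\phi-\theta\int_\LL\phi\prec\lambda\|\phi\|_2 .
\end{equation}
For Schwartz functions $\phi$ and $t\ge1/\ell$, \eqref{heat} and \eqref{dens} give $e^{-tA}\phi=g_t*\phi+O_\prec((\ell^2t)^{-1/3})$ on $\cC$. Integrate against $e^{-t}dt$; times below $1/\ell$ contribute $O(1/\ell)$. By the definition of $v$, we obtain on $\cC$
\[
\bar u_x-J(1+s-\Pi)\bar u_x=Jk_x+O_\prec(\ell^{-1/2}).
\]
By \eqref{neumann}, $u_x$ solves this equation without error. The inverse of $1-J(1+s-\Pi)$ is $1+R_s(1+s-\Pi)$. It is bounded on $L^\infty$, and its kernel is at most $\ell^Ce^{-c|x-x'|}$. Therefore
\begin{equation}\label{ulim}
u_x-\bar u_x\prec\ell^{-1/2}\quad\text{on }\cC .
\end{equation}
Using \eqref{dens} once more,
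\begin{equation}\label{Tlim}
T(x,x')=(g_{\kappa/2}*v)(x-x')+O_\prec(\ell^{-1/2}).
\end{equation}

\emph{Step 2: gradients.} Suppose $y=y_e$ and $y_e'$ lie in $\cC$, and put $\nabla_eu=\ell(u(y_e')-u(y_e))$. Consider
\[
w=u_x-\bar u_x(y)-\ell^{-1}\nabla\bar u_x(y)\cdot(h-h(y)).
\]
Within distance $2\ell^{-1/4}$ of $y$ we have $w\prec\ell^{-1/2}$, by \eqref{ulim}, Taylor's formula and proposition \ref{known}(4). Also $|\Delta_\omega w|\le C\ell^{-2}$. Lemma \ref{lip}, which is stated in the original units, applies with $R=\ell^{3/4}$ and gives
\begin{equation}\label{grad}
\nabla_eu_x=(h(y_e')-h(y_e))\cdot\nabla\bar u_x(y_e)+O_\prec(\ell^{-1/4}).
\end{equation}

\emph{Step 3: the effect of one edge.} Write $\cC^\pm=\cC(\omega^\pm)$, $u=u_x(\omega^-)$ and $u'=u_{x'}(\omega^+)$. If $F_e\ne\emptyset$, extend $u$ to $F_e$ by its value at the endpoint of $e$ in $\cC^-$. We have $\partial_eT(x,x')=\int_{\cC^+}k_xu'-\int_{\cC^-}uk_{x'}$. Test the equation for $u$ against $u'$ on $\cC^-$, and the equation for $u'$ against $u$ on $\cC^+$. The terms containing $Z$ are negligible. With $P_0=\theta^{-1}e^{-\kappa A_0}$, the remaining terms give
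\begin{align*}
\partial_eT(x,x')={}&-\ell^{-d}D^{-1}1_{\{e\subset\cC^-\}}\nabla_eu\,\nabla_eu'\\
&+\int_{F_e}\Big[\big(k_x-P_01_{\cC^-}u\big)u'+u\big(k_{x'}-P_01_{\cC^+}u'\big)+suu'\Big].
\end{align*}
Let $v_1=g_{\kappa/2}-g_\kappa*v$, so that $\hat v_1=(|\xi|^2-s)\hat v$. Insert \eqref{dens}, \eqref{ulim} and \eqref{grad}, and write $\mathsf x=y_e-x$, $\mathsf x'=y_e-x'$. Then
\begin{equation}\label{edge}
\begin{aligned}
\theta\ell^d\,\partial_eT(x,x')={}&|F_e|\big(v_1(\mathsf x)v(\mathsf x')+v(\mathsf x)v_1(\mathsf x')+s\,v(\mathsf x)v(\mathsf x')\big)\\
&-\nabla v(\mathsf x)\cdot X_e\nabla v(\mathsf x')+O_\prec(\ell^{-1/4}).
\end{aligned}
\end{equation}

\emph{Step 4: Fourier transforms.} By lemma \ref{reduce}(2) and remark \ref{interp}, the error in \eqref{edge} may be multiplied by $\jb{\mathsf x}^{-\infty}\jb{\mathsf x'}^{-\infty}$. This proves (T2). In the same way, the error in \eqref{Tlim} may be multiplied by $\jb{x-x'}^{-\infty}$. For $y_e=0$, the transform of the main term in \eqref{edge} is
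\[
\hat v(\xi)\hat v(\xi')\big(|F_e|(|\xi|^2+|\xi'|^2-s)-\xi\cdot X_e\xi'\big).
\]
It follows that $f-\bar f$ and $\lambda^{-2}S-\bar S$, with all their derivatives, are $\prec\ell^{-1/4}$. Since $T=KR_sK^*$, the transforms of $\bE T$ and $\partial_eT$ contain the factor $e^{-\kappa A_0/2}$ in each momentum variable. The remaining factors and their derivatives are $\prec\ell^C$, by lemma \ref{reduce}. Remark \ref{interp} now supplies the decay in $\xi,\xi'$ required in (T3).
\end{proof}

We write $f=f_\ell(\xi,s)$ from here on. By remark \ref{interp}, all derivatives of $f_\ell-\bar f$ in $(\xi,s)$ are $\prec\ell^{-1/4}$ for $|\xi|\le1$. For large $\ell$ and $|\xi|\le2/5$, the equation $f_\ell(\xi,s)=1$ therefore has exactly one solution $s=\Omega_\ell(\xi)$ in $[-1/4,1/4]$. The function $\Omega_\ell$ is even, and $\Omega_\ell-|\xi|^2\prec\ell^{-1/4}$ with all derivatives. For $0<s\le1/30$,
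\begin{equation}\label{sublevel}
\{\xi:f_\ell(\xi,s)\ge1\}=\{|\xi|\le1/5:\Omega_\ell(\xi)\le s\}.
\end{equation}

\begin{proposition}\label{disp}
There are homogeneous polynomials $P_j$ of degree $j$, equal to zero for odd $j$, and a smooth function $\Psi$ such that, uniformly for $|\xi|\le1/5$,
\[
\Omega_\ell=|\xi|^2+\sum_{j=3}^{d+1}\ell^{2-j}P_j+\ell^{-d}(P_{d+2}\ln\ell+\Psi)+O(\ell^{-d-1/5}).
\]
\end{proposition}

\begin{proof}
Let $r\in[1,2]$ and $|s|\le1/16$. Mark by a prime the operators constructed with $r\ell$ in place of $\ell$, and regard them as operators on $L^2(\LL)$. Then $A'=r^2A$ and $K'=e^{-(r^2-1)\kappa A_0/2}K$. With $q=1-r^{-2}e^{-(r^2-1)\kappa A_0}$,
\[
r^{-2}(A'+\Pi'-r^2s)=A+\Pi-s-K^*qK+(r^{-2}Z'-Z).
\]
Put $\tilde T=r^2KR'_{r^2s}K^*$. Its kernel is at most $Ce^{-c|x-x'|}$, and
\[
f_{r\ell}(r\xi,r^2s)=(1-q(\xi))\,(\bE\tilde T)(\xi).
\]
By the resolvent identity and lemma \ref{reduce}(3), $\tilde T=T+Tq\tilde T$ up to a negligible, rapidly decaying kernel.

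Let $\bar q=1-r^{-2}e^{-(r^2-1)\kappa|\xi|^2}$. The function $1-\bar f\bar q=(|\xi|^2+r^{-2}e^{-r^2\kappa|\xi|^2}-s)/\nu$ is bounded below by a positive constant. Hence $\varrho=(1-fq)^{-1}=1+O^*(1)$. The equation for $\tilde T$ can be written as $\tilde T=\varrho f+\varrho W(1+q\tilde T)$. Iterating it gives
\[
\tilde T=\varrho f+\varrho W\varrho+\varrho Wq\varrho W\varrho+O_\prec(\lambda^3\jb{x-x'}^{-\infty}).
\]
Take expectations and use \eqref{WmW}:
\[
f_{r\ell}(r\xi,r^2s)-1=\varrho\,(f_\ell-1)+(1-q)\varrho^2\int S(\xi,\xi')(q\varrho)(\xi')\,d\xi'+O_\prec(\lambda^3).
\]
For $|\xi|\le1/5$ choose $s=r^{-2}\Omega_{r\ell}(r\xi)$, so that the left side vanishes. Then $f_\ell-1\prec\lambda^2$, and hence $(1-q)\varrho=1+O_\prec(\lambda^2)$ at $\xi$. Since $\partial_s\bar f=e^{\kappa|\xi|^2}$ at $s=|\xi|^2$, the mean value theorem and (T3) give
\begin{equation}\label{step}
r^{-2}\Omega_{r\ell}(r\xi)-\Omega_\ell(\xi)=\ell^{-d}\big(\phi_r(\xi)+O(\ell^{-1/5})\big),
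\end{equation}
where
\[
\phi_r(\xi)=-e^{-\kappa|\xi|^2}\int\bar S(\xi,\xi')\frac{\bar q}{1-\bar f\bar q}(\xi')\,d\xi'\,\Big|_{s=|\xi|^2}
\]
is smooth in $(r,\xi)$. By remark \ref{interp}, \eqref{step} holds in every $C^n$ norm.

It remains to sum these increments. Let $a_j(\ell)$ be the homogeneous Taylor polynomial of degree $j$ at $0$ of $k\mapsto\ell^{-2}\Omega_\ell(\ell k)$, and let $\phi_{r,j}$ be that of $\phi_r$. By \eqref{step},
\[
a_j(r\ell)-a_j(\ell)=\ell^{j-d-2}\big(\phi_{r,j}+O(\ell^{-1/5})\big).
\]
If $j\le d+1$, then $a_j(\ell)$ has a limit $P_j$. Summing over $\ell,2\ell,4\ell,\dots$ gives
\[
a_j(\ell)=P_j+\ell^{j-d-2}\big(\tilde P_j+O(\ell^{-1/5})\big)
\]
with a polynomial $\tilde P_j$. If $j=d+2$, letting $\ell\to\infty$ shows that $\phi_{rr',j}=\phi_{r,j}+\phi_{r',j}$ for $rr'\le2$. So $\phi_{r,d+2}=P_{d+2}\ln r$ for some $P_{d+2}$, and
\[
a_{d+2}(\ell)=P_{d+2}\ln\ell+\tilde P_{d+2}+O(\ell^{-1/5}).
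\]
Finally, let $\phi^\flat$ denote $\phi$ minus its Taylor polynomial of degree $d+2$, so that $|\phi^\flat(\xi)|\le C\|\phi\|_{C^{d+3}}|\xi|^{d+3}$. Sum \eqref{step} with $r=2$ over the scales $\ell/2,\ell/4,\dots$ down to a bounded scale. This gives
\[
\Omega_\ell^\flat(\xi)=\ell^{-d}\sum_{n\ge1}2^{n(d+2)}\phi_2^\flat(2^{-n}\xi)+O(\ell^{-d-1/5}).
\]
The series converges with all derivatives. Adding $\sum_j\tilde P_j$ to it defines $\Psi$. Since $\Omega_\ell=\sum_{j\le d+2}\ell^{2-j}a_j(\ell)+\Omega_\ell^\flat$ is even and tends to $|\xi|^2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Fix $s\in(0,1/30]$. We first compute the measure of the set \eqref{sublevel}. Dropping the error in proposition \ref{disp} changes this measure by $O(\ell^{-d-1/5})$. After that, it is a smooth function of the three small parameters $\ell^{-2}$, $\ell^{-d}\ln\ell$ and $\ell^{-d}$. By Taylor's formula and the homogeneity of the $P_j$, it equals
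\[
\sum_{0\le j\le d/2}v_js^{d/2+j}\ell^{-2j}+\ell^{-d}\Big(2b_1s^d\ln\ell-\int\Psi\,\delta(|\xi|^2-s)\,d\xi\Big)+O(\ell^{-d-1/5}).
\]
The constants $v_j$ and $b_1$ do not depend on $s$, and $v_0=\int_{|\xi|\le1}d\xi$. For odd $d$ we have $P_{d+2}=0$ and hence $b_1=0$.

Let $\beta(s)$ be the number in theorem \ref{count}, and put $\gamma(s)=\beta(s)-\int\Psi\,\delta(|\xi|^2-s)\,d\xi$. Given a small $x>0$, choose $\ell=(s/x)^{1/2}$. Lemmas \ref{reduce}(4) and \ref{verify} and theorem \ref{count} yield
\[
N(Dx)-N(0)=\sum_{0\le j\le d/2}v_jx^{d/2+j}+x^d\Big(b_1\ln\frac1x+b_0\Big)+O(x^{d+1/200}),
\]
where $b_0=b_1\ln s+s^{-d}\gamma(s)$. The left side does not depend on $s$, so neither does $b_0$. Thus
\begin{equation}\label{match}
\gamma(s)=s^d\big(b_0+b_1\ln(1/s)\big),\qquad0<s\le1/30 .
\end{equation}

We determine the constants from the behaviour of $\gamma$ at $s=0$. In the rest of the proof, smooth means smooth up to $s=0$. The spherical mean of $\Psi$ is a smooth even function of the radius. So the second term of $\gamma$ is $s^{d/2-1}$ times a smooth function. Let $\bar Q(s,y)$ be the mean of $Q$ over $|\xi|^2=s$, $|\xi'|^2=y$. It is the polynomial
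\[
\bar Q(s,y)=\frac{p(1-p)}{\theta^2}\sum_{i=1}^d\bE\big[m_i^2y^2+d^{-2}\|X_i\|_{\rm HS}^2\,sy\big].
\]
Put $H(s,y)=\bar Q(s,y)e^{-\kappa y}/(y+e^{-\kappa y}-s)$. Since $\hat v^2\nu=\bar f$ and $\bar f-1=(s-|\xi|^2)/\nu$, polar coordinates give
\[
\beta(s)=\Big(\frac{dv_0}2\Big)^2s^{d/2-1}\pv\int_0^\infty\frac{y^{d/2-1}H(s,y)}{y-s}\,dy .
\]

Suppose $d$ is odd. We have $\pv\int_0^\infty y^{-1/2}(y-s)^{-1}dy=0$, so we may subtract from $y^{(d-1)/2}H(s,y)$ its value at $y=s$. This shows that the principal value in $\beta$ is smooth. By \eqref{match}, $s^{1-d/2}\gamma(s)=b_0s^{d/2+1}$ is smooth, which forces $b_0=0$.

Suppose $d$ is even. Subtract $s^{d/2-1}H(s,s)1_{[0,1]}(y)$ from the numerator. This shows that the principal value is $s^{d/2-1}H(s,s)\ln(1/s)$ plus a smooth function. Since $H(s,s)=s^2\bar Q(1,1)$, comparison with \eqref{match} gives
\[
b_1=(dv_0/2)^2\,\bar Q(1,1).
\]
In this case $b_0$ is absorbed into the term $j=d/2$.

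Setting $x=E/D$ gives the expansion, with $c_0=v_0D^{-d/2}$ and $b=b_1D^{-d}$. With positive probability, one endpoint of $e_i$ is isolated in $\omega^-$ and the other lies in $\cC(\omega^-)$. Hence $\bE m_i=\bE|F_{e_i}|>0$, and $b>0$ for even $d$.
\end{proof}

The theorem also counts eigenvalues in intervals shorter than the Rayleigh width $E^{1+d/2}$. If $\eta\ge E^{1+d/2+1/300}$ and $\eta/E\to0$, then
\[
N(E+\eta)-N(E)=(1+o(1))\,\tfrac d2c_0E^{d/2-1}\eta\qquad(E\searrow0).
\]
Finally, consider the Dirichlet Laplacian $\Delta_\omega+2(2d-\deg_\omega)$ of \cite{KM,MS}. Conjugation by $(-1)^{x_1+\dots+x_d}$ turns it into $4d-\Delta_\omega$. Theorem \ref{main} therefore describes the upper spectral edge of that operator as well.

\end{document}
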